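\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\scrC}{\mathcal{C}}
\newcommand{\scrE}{\mathcal{E}}
\newcommand{\scrL}{\mathcal{L}}
\newcommand{\scrP}{\mathcal{P}}
\newcommand{\scrS}{\mathcal{S}}
\newcommand{\scrW}{\mathcal{W}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dd}{\,d}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
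\DeclareMathOperator{\htop}{ht}
\DeclareMathOperator{\supp}{supp}

\title[The optimal error term in large dimension]{The optimal error term for counting spheres in Kleinian packings of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\scrP$ be a bounded Kleinian sphere packing in $\RR^n$ whose residual set has dimension $\delta$, and let $n$ be larger than an absolute constant. We show that the number of spheres of radius at least $T^{-1}$ is a finite sum of main terms plus an error which is $O(T^{\delta-1+\varepsilon})$ in mean square. If $\scrP$ is a M\"obius image of an integral packing, the bound holds for every $T$. The exponent $\delta-1$ is best possible in both statements. We also obtain the optimal mean-square exponent in the hyperbolic lattice point problem, for every lattice of large dimension and every pair of points.

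The proof combines a sharp mean value estimate for exponential sums over orbits of thin groups with a multiplicative inequality of Bentkus--G\"otze type for approximate groups.
\end{abstract}
\maketitle

\section{Introduction}

Let $\scrP$ be a bounded Kleinian sphere packing in $\RR^n$ (cf.~\cite{KK}). Thus $\scrP$ is an infinite family of spheres $\Sigma$ bounding disjoint open balls in $\RR^n\cup\{\infty\}$, one ball contains $\infty$, and the union of the balls is the domain of discontinuity of a geometrically finite group $\Gamma$ of isometries of $\HH=\HH^{n+1}$. Let $\delta$ be the critical exponent of $\Gamma$. Writing $\mathsf r(\Sigma)$ for the radius of $\Sigma$, we set
\[
 N(T)=\#\{\Sigma\in\scrP:\mathsf r(\Sigma)\ge T^{-1}\},\qquad
 Z(s)=\sum_{\Sigma\in\scrP}\mathsf r(\Sigma)^s .
\]
Let $\scrL$ be the non-negative Laplace operator on $\Gamma\backslash\HH$. Its spectrum below $n^2/4$ consists of finitely many eigenvalues \cite{LP}. Let $\scrE$ be the set of $s>\max(\delta-1,n/2)$ such that $s(n-s)$ is one of them. The series $Z(s)$ continues meromorphically to $\Ree s>n/2$ (Lemma~\ref{lem:zeta}), and we define
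\begin{equation}\label{eq:error}
 E(T)=N(T)-\sum_{s\in\scrE}c_sT^s,\qquad c_s=s^{-1}\Res_{s}Z .
\end{equation}
Here $c_\delta>0$. The basic problem is to find the true size of $E(T)$.

The packing is \emph{integral} if all the curvatures $\mathsf r(\Sigma)^{-1}$ are integers. In that case $N$ is constant between consecutive integers, while the main term grows by about $\delta c_\delta T^{\delta-1}$. So $E(T)$ is not $o(T^{\delta-1})$, even in mean square. We show that in large dimension this obstruction gives the correct exponent.

\begin{thm}\label{thm:packing}
There is an absolute constant $n_0$ such that the following holds for every $n\ge n_0$, every bounded Kleinian sphere packing $\scrP$ in $\RR^n$, and every $\varepsilon>0$.
\begin{enumerate}[(i)]
\item For $X\ge2$,
\begin{equation}\label{eq:ms}
 \Big(\frac1X\int_X^{2X}|E(T)|^2\dd T\Big)^{1/2}\ll X^{\delta-1+\varepsilon}.
\end{equation}
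\item If $\scrP$ is a M\"obius image of an integral packing, then for $T\ge2$,
\begin{equation}\label{eq:pw}
 E(T)\ll T^{\delta-1+\varepsilon}.
\end{equation}
\end{enumerate}
\end{thm}

The same proof applies to orbits. We view $\HH$ as a hyperboloid in $\RR^{n+2}$. For $z,w\in\HH$, let $N(T)$ count the $\gamma\in\Gamma$ with $\cosh\dist(z,\gamma w)\le T$, let $Z(s)=\sum_\gamma\cosh\dist(z,\gamma w)^{-s}$, and again define $E(T)$ by \eqref{eq:error}.

\begin{thm}\label{thm:orbit}
For $0<\tau\le1$ there is $n_0(\tau)$ with the following property. Let $n\ge n_0(\tau)$, and let $\Gamma$ be a geometrically finite group of isometries of $\HH^{n+1}$ with $\delta\ge n-1+\tau$, for instance any lattice.
\begin{enumerate}[(i)]
\item The bound \eqref{eq:ms} holds for all $z,w\in\HH$.
\item If $\Gamma w$ lies in a lattice of $\RR^{n+2}$, then \eqref{eq:pw} holds for all $z\in\HH$.
\end{enumerate}
\end{thm}

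Theorem~\ref{thm:packing} shows at once that curvatures have the expected distribution in very short intervals.

\begin{cor}
Let $n\ge n_0$ and $0<\eta<1$. If $\scrP$ is a M\"obius image of an integral packing, then
\[
 N(T+T^\eta)-N(T)\sim\delta c_\delta T^{\delta-1+\eta}.
\]
For an arbitrary $\scrP$ this holds as $T\to\infty$ outside a set of density zero.
\end{cor}

\begin{rmk}
The exponent $\delta-1$ is attained for every $n\ge n_0$. Integral Kleinian packings exist in all dimensions, and their symmetry groups preserve an isotropic rational form \cite{KK}. Sending a rational point inside one of the balls to $\infty$ and rescaling gives a bounded integral packing. For Theorem~\ref{thm:orbit}, take $\Gamma$ to be the group of integral isometries and $z=w=(1,0,\dots,0)$.

The constant $n_0$ is effective but large, and we have not computed it. We prove nothing new for circles, and we do not know whether \eqref{eq:pw} holds without an integrality hypothesis.
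\end{rmk}

\begin{rmk}\leavevmode
\begin{enumerate}[(1)]
\item For orbits, Lax and Phillips \cite{LP} save the power $(2\delta-n)/(n+2)$ of $T$ over the main term, up to logarithms. This is always less than the power $1$ saved here. Phillips and Rudnick \cite{PR} showed that the error can be $\Omega(T^{n-1})$ for lattices when $n\ge3$. Katsivelos \cite{Kat} obtained $O(T^{n-1+\varepsilon})$ for an average over $z=w$ on compact quotients, assuming conjectures on quantum variance and spectral exponential sums.
\item Kontorovich and Oh \cite{KO} proved $N(T)\sim cT^\delta$ for Apollonian packings. Kontorovich and Lutsko \cite{KL} obtained a power saving in all dimensions, which depends on the spectral gap and is less than $1$. For circles, Edwards \cite{Ed} removed the dependence on the gap and reached the Lax--Phillips exponent $(\delta+1)/2$, with $(\delta+2)/3$ in mean square. We use his continuation of $Z(s)$ to treat the low frequencies.
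\item The Euclidean model for our results is the optimal error term for lattice points in ellipsoids, due to Bentkus and G\"otze \cite{BG} in dimension at least $9$ and to G\"otze \cite{Go} in dimension at least $5$. A multiplicative inequality in \cite{BG} keeps the large values of a theta sum apart. We have no theta sum, and in general no lattice. Instead we cut an orbit into pieces which lie in approximate groups, as in the flattening argument of Bourgain and Gamburd \cite{BGa}, and prove such an inequality on each piece. The bilinear treatment of a thin orbit follows Bourgain and Kontorovich \cite{BK}.
\item Our mean value estimate uses the iteration of Bourgain and Demeter \cite{BD} and the passage from paraboloids to cones of Pramanik and Seeger \cite{PS}. Decoupling for fractal subsets of the parabola was studied in \cite{CD}. We also need Fourier decay of the Patterson--Sullivan measure with an exponent independent of $\Gamma$ and $n$. Decay is known for convex cocompact groups \cite{Kh}, and with an explicit exponent for Fuchsian Schottky groups with $\delta>1/2$ \cite{LS}. Our argument is in the spirit of Kaufman \cite{Kau}.
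\end{enumerate}
\end{rmk}

\begin{rmk}
After passing to a subgroup of finite index, we assume that $\Gamma$ is torsion-free and preserves orientation. Every Kleinian packing has $\delta\ge n-1+\tau$ for an absolute $\tau>0$ (Lemma~\ref{lem:larman}), so we prove both theorems together. We fix $\tau$ and take $n$ large in terms of $\tau$. The letters $C,c$ denote positive constants \emph{depending only on $\tau$}. Implied constants may depend on $n$, $\Gamma$, the packing or base points, and $\varepsilon$.
\end{rmk}

\textbf{Organization:} Section~\ref{sec:geom} collects the geometry. Section~\ref{sec:decay} proves Fourier decay, and Section~\ref{sec:mean} the mean value estimate. Section~\ref{sec:mult} contains the multiplicative inequality and its consequences. The theorems are proved in Section~\ref{sec:proof}. The appendices treat $Z(s)$ and the lower bound for $\delta$.

\section{Orbits in Minkowski space}\label{sec:geom}

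Let $d=n+2$ and $\ip xy=x_0y_0-x_1y_1-\dots-x_{n+1}y_{n+1}$ on $\RR^d$, so that $\ip p{p'}=\cosh\dist(p,p')$ on $\HH$. We choose coordinates in which $o=(1,0,\dots,0)$ lies in the convex hull of the limit set $\Lambda$, and write $|\cdot|$ for the Euclidean norm. An isometry $g$ has singular values $\norm g,1,\dots,1,\norm g^{-1}$, where $\norm g=e^{\dist(o,go)}$. We identify $S^n$ with the null vectors $x$ having $\ip xo=1$. Then $g$ acts by $x\mapsto gx/\ip{gx}o$, with conformal derivative $\ip{gx}o^{-1}$. Let $x_g\in S^n$ be the direction of $go$, and let $x(t)$ be the point at distance $t$ from $o$ in the direction $x$. We write $\ee(t)=e^{2\pi it}$ and $\widehat\sigma(\xi)=\int\ee(\ip\xi y)\dd\sigma(y)$.

In both problems $N(T)=\#\{w\in\scrW:|\ip zw|\le T\}$ for a vector $z$ and a $\Gamma$-invariant set $\scrW\subset\RR^d$. For orbits, $\scrW=\Gamma w$. For packings, $z$ is the null vector with $\ip zp=\htop(p)^{-1}$, where $\htop$ is the height in the upper half-space. The set $\scrW$ consists of the unit normals $w_\Sigma$ of the planes $\Pi_\Sigma$ bounded by the spheres, signed so that $\ip{w_\Sigma}p\ge0$ on the convex hull. Then $\ip z{w_\Sigma}=\mathsf r(\Sigma)^{-1}$, except that the sign is reversed for the outer sphere.

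If a M\"obius image of $\scrP$ is integral, there is a null vector $z'$ with $\ip{\gamma z'}w\in\ZZ$ for all $\gamma\in\Gamma$ and $w\in\scrW$. The orbit $\Gamma z'$ spans $\RR^d$, since $\Lambda$ lies in no sphere. So in part (ii) of either theorem, $\scrW$ lies in a lattice of $\RR^d$.

Let $\scrC$ be a sufficiently large bounded neighbourhood of the convex hull, and let $h(p)=\dist(p,\Gamma o)$. Call $p\in\scrC$ \emph{thick} if $h(p)\le h_0$, where $h_0$ is so large that all other points of $\scrC$ lie in disjoint cusp horoballs. An \emph{excursion} of a geodesic is a maximal segment without thick points. Let $\mu$ be the Patterson--Sullivan measure seen from $o$, and let $\phi_0(p)=\int\ip xp^{-\delta}\dd\mu(x)$ be the base eigenfunction. We use the following standard facts \cite{Su,SV}.

\begin{enumerate}[(G1)]
\item The \emph{shadow} of $\gamma\in\Gamma$, a cap with centre $x_\gamma$ and radius a large multiple of $\norm\gamma^{-1}$, has $\mu$-measure $\asymp\norm\gamma^{-\delta}$. The shadows with $\norm\gamma\asymp Y$ have bounded overlap. Taking shadows from $p$ gives $\#\{\gamma:\ip{\gamma o}p\asymp Y\}\ll\phi_0(p)Y^\delta$ for every $p$.
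\item For $x\in\Lambda$ we have $\mu(B(x,e^{-t}))\asymp e^{-\delta t+(k-\delta)h(x(t))}$, where $k\le n$ is the rank of the cusp containing $x(t)$, if there is one. In particular $\mu(B(x,r))\ll r^{n-2}$.
\item Each cusp stabilizer has $O(e^{n\ell/2})$ elements with $\norm\gamma\le e^\ell$. Hence there are $O(e^{\delta t-n\ell/4})$ elements with $\norm\gamma\asymp e^t$ for which $[o,\gamma o]$ ends, up to bounded distance, with an excursion of length at least $\ell$. Summing shadows gives $\mu\{x:h(x(t))\ge\ell\}\ll e^{-n\ell/2}$.
\item In a cusp of rank $k$ we have $\phi_0\asymp e^{(k-\delta)h}$ on $\scrC$, and the part of $\Gamma\backslash\scrC$ with $h\ge\ell$ has volume $O(e^{-k\ell})$. Hence $\phi_0\gg e^{-\delta h}$ and $\int_{\Gamma\backslash\scrC}\phi_0^2e^{nh/2}<\infty$.
\end{enumerate}

\begin{lem}\label{lem:foot}
In the packing case, suppose that a unit segment in the convex hull ends on $\Pi_\Sigma$ and is perpendicular to it. Then this endpoint is within bounded distance of $\Gamma o$.
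\end{lem}

\begin{proof}
It suffices to exclude endpoints deep in a cusp, which we place at $\infty$. The cusp has rank $n$ or $n-1$. In the first case the planes $\Pi_\Sigma$ have bounded height. In the second, the hull at great height is a vertical slab of bounded Euclidean width. A unit segment perpendicular to a side of the slab at great height leaves the slab.
\end{proof}

\section{Convolutions of the Patterson--Sullivan measure}\label{sec:decay}

We first record a form of the volume bound for the fractal uncertainty principle (cf.~\cite{DZ}).

\begin{lem}\label{lem:gate}
Let $\nu_1,\nu_2$ be measures on $S^n$ giving mass at most $r^{n-2}$ to each cap of radius $r$. The operator $L^2(\nu_1)\to L^2(\nu_2)$ with kernel $|x-y|^{it}$ has norm $O((1+|t|)^{2-n/2})$.
\end{lem}

\begin{proof}
Restrict the kernel smoothly to $|x-y|\asymp\rho$, and put $\rho'=\rho/(1+|t|)$. The mixed Hessian of $\log|x-y|$ is non-degenerate. By H\"ormander's theorem \cite{Ho} and rescaling, the norm on $L^2(S^n)$ is $O(\rho^n(1+|t|)^{-n/2})$. The same bound holds for the derivatives of the kernel, each derivative being multiplied by $\rho'$. On caps of radius $\rho'$ the measures are at most $O(\rho'^{-2})$ times the volume. By Sobolev's inequality on these caps, passing to $\nu_1,\nu_2$ costs a factor $\rho'^{-1}$ in each variable. Now sum over dyadic $\rho$.
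\end{proof}

\begin{prop}\label{prop:flat}
There is an integer $k\ge3$, depending only on $\tau$, with the following property. Let $b\ge1$, and let $v$ lie in the closed forward light cone, with $b^{-1}\le|v|\le b$. Let $\mu_v$ be the image under $x\mapsto x/\ip xv$ of the restriction of $\mu$ to $\{\ip xv\ge b^{-1}\}$. Then every convolution of $2k-1$ measures, each equal to $\mu_v$ or its reflection in $0$, has density $O_b(1)$ in the affine hyperplane on which it is supported.
\end{prop}

\begin{proof}
We may replace the restriction by a smooth majorant $\chi$ supported in $\{\ip xv\ge(2b)^{-1}\}$. The values of the Fourier transform on the hyperplane are then
\[
 I=\int\chi\,\ee(\lambda\Phi)\dd\mu,\qquad \Phi(x)=\zeta(x)/\ip xv,
\]
where $\zeta$ is a bounded linear form whose restriction to $v^\perp$ has norm $1$. By (G2) and Plancherel's theorem, the square of this transform has integral $O(\lambda^3)$ over the ball of radius $\lambda$. It therefore suffices to prove $I\ll\lambda^{-c}$.

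Write $\lambda=R^6$, $Y=R^3$ and $L=R^{\eta/n}$, where $\eta>0$ will be small in terms of $\tau$. The notation $A\lessapprox B$ means $A\ll L^{Cn}B$.

\emph{Step 1: rescaling.} Take a smooth partition of unity subordinate to caps of radius $Y^{-1}$, and choose a point $x^j\in\Lambda$ in each cap meeting $\Lambda$. The image of $x\mapsto x/\ip xv$ is a uniformly convex piece of an ellipsoid or paraboloid. So $|\nabla\Phi|\ge L^{-1}$ outside two caps of radius $O(L^{-1})$. We discard the $j$ with $|\nabla\Phi(x^j)|<L^{-1}$ or $h(x^j(\log Y))>\log L$. By (G2) and (G3), this changes $I$ by $O(L^{-n/2})$.

For the other $j$, choose $\gamma_j\in\Gamma$ with $\gamma_jo$ within $\log L$ of $x^j(\log Y)$. By conformality of $\mu$, the corresponding part of $I$ is
\[
 Y^{-\delta}\int\chi_j\,\ee(\Phi_j)\dd\mu,\qquad\Phi_j=\lambda\Phi\circ\gamma_j,\quad\norm{\chi_j}_{C^1}\lessapprox1 .
\]
Near $\supp\chi_j$, the map $\gamma_j$ is a contraction by $Y$ composed with a map of distortion $L^{C}$. Put $y_j=x_{\gamma_j^{-1}}$, and note that
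$\ip{\gamma_jx}o=\norm{\gamma_j}^{-1}+\frac14(\norm{\gamma_j}-\norm{\gamma_j}^{-1})|x-y_j|^2$. So near $\supp\chi_j$ we have
\[
 |x-y_j|\gg L^{-C},\qquad L^{-C}R^3\ll|\nabla\Phi_j|\ll L^CR^3,\qquad|\nabla^2\Phi_j|\ll L^CR^3,
\]
and, for some real number $b_j$,
\begin{equation}\label{eq:grad}
 \log|\nabla\Phi_j(x)|=b_j-2\log|x-y_j|+O(L^C/R).
\end{equation}
Let $\nu_j$ be the uniform measure of mass $Y^{-\delta}$ on $B(y_j,Y^{-1})$. Each element of $\Gamma$ occurs $\lessapprox1$ times among the $\gamma_j$. By (G1) and (G2), $\sum_j\nu_j$ gives mass $\lessapprox r^{n-2}$ to every cap of radius $r$.

\emph{Step 2: linearization.} Partition $\Lambda$ into the Voronoi cells $B$ of a maximal $R^{-2}$-separated subset. By (G2) and (G3), all $x$ outside a set of measure $O(R^{-c})$ satisfy
\[
 \mu(B(x,R^{-3}))\ll R^{-3\delta+\tau/4},\qquad\mu(B_x)\gg R^{-2\delta-\tau/4},
\]
where $B_x$ is the cell containing $x$. Let $\mu_B$ be the restriction of $\mu/\mu(B)$ to these points of $B$, in normal coordinates at the centre of $B$. It gives mass $O(R^{-\delta+\tau/2})$ to balls of radius $R^{-3}$, and its support has diameter $O(R^{-2})$. Cover $\{|\omega|\ll L^CR^3\}$ by cubes of side $R^2$. By Plancherel's theorem, the sum over these cubes of $\sup|\widehat\mu_B|^2$ is
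\[
 \lessapprox R^{n-\delta+\tau/2}\le R^{1-\tau/2}.
\]
Let $m_B(s)$ be the supremum of $|\widehat\mu_B(\omega)|$ over the $\omega$ with $L^{-C}R^3\ll|\omega|\ll L^CR^3$ and $\log|\omega|=s+O(L^C/R)$. Each cube is relevant to a set of $s$ of measure $\lessapprox R^{-1}$, so
\begin{equation}\label{eq:mB}
 \int m_B(s)^2\dd s\lessapprox R^{-\tau/2}.
\end{equation}
On a cell, $\chi_j$ is constant and $\Phi_j$ is affine, up to errors $\lessapprox R^{-1}$. Let $\varrho_x$ be the sum over $j$ of the images of $\nu_j$ under $y\mapsto b_j-2\log|x-y|$. Then \eqref{eq:grad} gives
\[
 |I|\ll L^{-n/2}+L^{Cn}\Big(R^{-c}+\iint m_{B_x}(s)\dd\varrho_x(s)\dd\mu(x)\Big).
\]

\emph{Step 3.} By Lemma~\ref{lem:gate}, $\int|\widehat\varrho_x(t)|^2\dd\mu(x)\lessapprox(1+|t|)^{4-n}$. Hence $\int\norm{\varrho_x}_2^2\dd\mu(x)\lessapprox1$. Cauchy--Schwarz and \eqref{eq:mB} now give $I\ll R^{-\eta/2}+R^{C\eta-c}$, and we take $\eta$ small.
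\end{proof}

\section{A mean value estimate}\label{sec:mean}

From now on $q=8k$. An \emph{$M$-family} is a family of vectors $(u_\gamma)_{\gamma\in G}$, $G\subset\Gamma$, such that
\[
 \norm\gamma\asymp M,\qquad\ip{u_\gamma}o\asymp M,\qquad|\gamma^{-1}u_\gamma|\ll1 .
\]
These conditions persist if each $u_\gamma$ is multiplied by its own factor in $[1,2]$. Fix a smooth compactly supported $\chi\ge0$ on $\RR^d$ which is positive on the unit ball. For $r\ge M^{-1}$ put
\[
 f_G(\xi)=\widehat\chi(r\xi)\sum_{\gamma\in G}\ee(\ip\xi{u_\gamma}),\qquad I_r(G)=r^d\int_{\RR^d}|f_G|^q .
\]
Up to constants, $I_r(G)$ is at most the number of solutions of
\[
 |u_{\gamma_1}+\dots+u_{\gamma_{q/2}}-u_{\gamma_{q/2+1}}-\dots-u_{\gamma_q}|\ll r,
\]
and at least the number of $q$-tuples whose sum lies in any given ball of radius $r$. Let
\[
 \Theta_M(r)=M^{2-n}\max(r^4,r^{n-2}).
\]

\begin{prop}\label{prop:mean}
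For every $M$-family and $r\ge M^{-1}$, we have $I_r(G)\ll M^{q\delta+\varepsilon}\Theta_M(r)$.
\end{prop}

The essential case is $\Theta_M(M^{-1})=M^{-d}$. It says that sums of $q$ vectors are no more concentrated than a uniformly random point of $\ZZ^d$ of size $M$.

\begin{proof}
The vector $u_\gamma$ is within $O(1)$ of the line $\RR x_\gamma$. So a unit ball contains $O(1)$ of the vectors. By (G1) and (G2), a ball of radius $r\ge1$ contains $O(M^\delta(r/M)^{n-2})$ of them. This proves the result for $r\ge1$.

Let $r\le1$. Put $R=M^\varepsilon$, choose $A$ with $d(3/4)^A\le\varepsilon$, and put $t_*=3^{-A-2}\log R$. Splitting $G$ into $O(R)$ parts, at the cost of a factor $R^q$, we may assume that $\ip{u_\gamma}o=M'(1+O(R^{-1}))$ for a fixed $M'\asymp M$. Say that $G$ \emph{lies beyond} $\gamma_0\in\Gamma$ if $\gamma_0o$ is within $h_0$ of $[o,\gamma o]$ for all $\gamma\in G$.

\smallskip
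\emph{Claim.} Suppose that $G$ lies beyond $\gamma_0$ and $\norm{\gamma_0}\le R^{-1}\sqrt{M/r}$. Then there are $t\ge t_*$ and a subset $G'\subset G$ lying beyond an element of norm $\asymp e^t\norm{\gamma_0}$, such that
\begin{equation}\label{eq:step}
 I_r(G)\ll(\log M)^{O(1)}e^{(q\delta-d+\varepsilon)t}I_r(G').
\end{equation}

Assume the claim and start with $\gamma_0=1$. After $O_\varepsilon(1)$ steps we reach a set $G'$ lying beyond an element of norm $Y>R^{-1}\sqrt{M/r}$. We have $\#G'\ll(M/Y)^\delta$, and $I_r(G')\ll(\#G')^{q-1}$ because $r\le1$. Since $0<d-\delta\le3$,
\[
 I_r(G)\ll M^{q\delta+O(\varepsilon)}Y^{-d}(M/Y)^{-\delta}\ll M^{q\delta+O(\varepsilon)}M^{-d}(rM)^{(d-\delta)/2},
\]
which suffices. It remains to prove the claim.

\emph{Step 1: choice of times.} Measure time along $[o,\gamma o]$ from a point near $\gamma_0o$. Put $t_{-1}=t_*$, and let $t_a$ be the first time $\ge2t_{a-1}$ at which the geodesic is thick. Stop when $t_a>3t_{a-1}$ or $a=A$. Splitting $G$ into $(\log M)^{O(1)}$ parts, we may assume that the stopping rule is the same for all $\gamma$, and that the $t_a$ are independent of $\gamma$ up to $O(1)$. For each $a$, assign to $\gamma$ an element $g\in\Gamma$ such that $\gamma_0go$ is within $h_0$ of the point at time $t_a$. Then $\norm g\asymp e^{t_a}$. This gives a decomposition $f=f_G=\sum_gf_{a,g}$, where $f_{a,g}$ belongs to a subset lying beyond $\gamma_0g$.

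If we stop because $t_a>3t_{a-1}$, an excursion of length at least $t_a/3$ ends at time $t_a$. By (G3) only $O(e^{(\delta-n/12)t_a})$ elements $g$ occur. Since $qn/12\ge d$, the triangle inequality gives \eqref{eq:step}. So we may assume that
\[
 2t_a-O(1)\le t_{a+1}\le3t_a+O(1)\quad(0\le a<A),\qquad e^{2t_A}\ll R .
\]

\emph{Step 2: rescaling.} Change variables so that $u_\gamma$ becomes $\tilde u=\norm{\gamma_0}M^{-1}\gamma_0^{-1}u_\gamma$. This multiplies all the $L^q$-norms by the same factor. We have $|\tilde u|\ll1$ and $\ip{\tilde u}v=1+O(R^{-1})$, where $v$ is a multiple of $\gamma_0^{-1}o$ with $|v|\asymp1$. The spectrum of the cutoff $\widehat\chi(r\xi)$ now lies in a ball of radius $O(r\norm{\gamma_0}^2/M)=O(R^{-2})$.

Let $P_g=\norm g^{-1}gB(0,1)$. This ellipsoid has volume $\asymp e^{-dt_a}$ and contains a ball of radius $\asymp e^{-2t_a}$. The spectrum of $f_{a,g}$ lies in a bounded dilate of $P_g$. It therefore also lies within $O(e^{-t_a})$ of the point $y_g=x_g/\ip{x_g}v$, and $\ip{x_g}v\gg1$.

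Put $w_a(\xi)=e^{-dt_a}(1+e^{-t_a}|\xi|)^{-2d}$, and define
\[
 W_{a,g}=|f_{a,g}|^q*w_a,\qquad\Phi_a^q=e^{(q-1)\delta t_a}\sum_gW_{a,g}.
\]
As the spectrum of $f_{a,g}$ has diameter $O(e^{-t_a})$, we have $|f_{a,g}|^q\ll W_{a,g}$. There are $O(e^{\delta t_a})$ elements $g$, so H\"older's inequality gives
\begin{equation}\label{eq:Phi}
 |f|\ll\Phi_a,\qquad e^{(2k-1)\delta t_a}\sum_g|f_{a,g}|^{2k}\ll\Phi_a^{2k}.
\end{equation}

\emph{Step 3: the main inequality.} We show that, for $a<A$,
\begin{equation}\label{eq:main}
 \int|f|^{2k}\,\Phi_a^q\,\Phi_{a+1}^{-2k}\ll e^{-dt_a}\int\Phi_a^q .
\end{equation}
The ratio $\Phi_{a+1}(\xi)/\Phi_{a+1}(\xi')$ is at most a fixed power of $1+e^{-t_{a+1}}|\xi-\xi'|$. Convolving with a non-negative Schwartz function, we obtain $\Psi\asymp\Phi_{a+1}^{-2k}$ with spectrum in the ball of radius $e^{-t_{a+1}}$. Fix $g$ at level $a$, and expand $\int|f|^{2k}W_{a,g}\Psi$ using the decomposition of $f$ at level $a+1$. The spectrum of $W_{a,g}\Psi$ lies in a bounded dilate of $P_g$. So the term indexed by $g_1,\dots,g_{2k}$ vanishes unless
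\begin{equation}\label{eq:plank}
 y_{g_1}+\dots+y_{g_k}-y_{g_{k+1}}-\dots-y_{g_{2k}}\in O(1)P_g\cap v^\perp .
\end{equation}
This section has $(n+1)$-dimensional volume $O(e^{-dt_a})$, because the symmetric convex body $O(1)P_g$ contains a point $\tilde u$ with $\ip{\tilde u}v\asymp1$.

Fix one of the $g_i$. Condition \eqref{eq:plank} persists, with a larger constant, when each of the other $x_{g_i}$ is moved within its shadow. By (G1) and Proposition~\ref{prop:flat}, it therefore has $O(e^{(2k-1)\delta t_{a+1}-dt_a})$ solutions in the other variables. The inequality of arithmetic and geometric means and \eqref{eq:Phi} give
\[
 \int|f|^{2k}W_{a,g}\Psi\ll e^{-dt_a}\int\Phi_{a+1}^{2k}W_{a,g}\Psi\ll e^{-dt_a}\int W_{a,g}.
\]
Summing over $g$ proves \eqref{eq:main}.

\emph{Step 4.} Put $\lambda_a=\frac34 4^{-a}$ for $a<A$ and $\lambda_A=4^{-A}$. These numbers sum to $1$. Since $q=8k$, we have
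\[
 |f|^q\ll(\Phi_A^q)^{\lambda_A}\prod_{a<A}\big(|f|^{2k}\Phi_a^q\Phi_{a+1}^{-2k}\big)^{\lambda_a}.
\]
Indeed $\Phi_1,\dots,\Phi_{A-1}$ cancel on the right, while $\Phi_0$ and $\Phi_A$ have positive exponents and dominate $|f|$. H\"older's inequality and \eqref{eq:main} give
\[
 \int|f|^q\ll e^{d4^{-A}t_A}\max_{0\le a\le A}e^{-dt_a}\int\Phi_a^q .
\]
Here $d4^{-A}t_A\le\varepsilon t_0+O(1)$ and $\int\Phi_a^q\ll e^{q\delta t_a}\max_g\int|f_{a,g}|^q$. This proves the claim.
\end{proof}

\section{A multiplicative inequality}\label{sec:mult}

This section does not involve $\Gamma$. Let $X=M^2$ and $D\ge1$. Consider a finitely supported positive measure of mass at most $1$ on a ball $B(0,O(M))\subset\RR^d$. We call it \emph{$D$-regular} if every measure $\alpha'$ obtained from it by dilating each atom by its own factor in $[1,2]$ satisfies
\[
 \alpha'^{*q}(B(y,r))\le D\,\Theta_M(r)\qquad(y\in\RR^d,\ r\ge M^{-1}).
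\]
Restrictions of $D$-regular measures are $D$-regular. For $K\ge1$, we call the measure \emph{$K$-structured} if its support $B$ is such that the $M^{-1}$-neighbourhood of the sumset $qB-qB$ has volume at most $K$.

Fix $D$-regular measures $\alpha,\beta$, and put
\[
 S(\theta)=\int\widehat\beta(\theta u)\dd\alpha(u),\qquad m(\theta)=\max\Big(|\theta|,\frac1{1+X|\theta|}\Big),\qquad a=\frac n{4q}.
\]

\begin{prop}\label{prop:core}
We have
\[
 \Big(\int_{-1/2}^{1/2}|S|^2m^{-8}\dd\theta\Big)^{1/2}\ll D^{C/n}X^{-1/2}.
\]
If $\beta$ is $O(1)$-structured, then also $\int_{-1/2}^{1/2}|S|\,m^{-4}\dd\theta\ll D^{C/n}X^{-1}$.
\end{prop}

We use the double large sieve \cite[Lemma~2.4]{BI} in the following form. Let $\sigma_1,\sigma_2$ be complex measures of total variation at most $1$, supported in balls about $0$ of radii $R_1,R_2$ with $R_1R_2\gg1$. Then
\[
 \Big|\int\widehat\sigma_1\dd\sigma_2\Big|^2\ll(R_1R_2)^d\,\sup_y|\sigma_1|(B(y,R_2^{-1}))\,\sup_y|\sigma_2|(B(y,R_1^{-1})).
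\]
In the next two lemmas, $X^{-1}\le\eta\le1$ and $r=(\eta M)^{-1}$. The integrals with respect to $\alpha$ may be taken over any set of $u$ on which the hypotheses hold.

\begin{lem}\label{lem:dls}
Let $\sigma$ be a complex measure of total variation at most $1$ on $B(0,O(M))$, and let $\eta\le|\theta_u|\le2\eta$. Then
\begin{equation}\label{eq:dls}
 \Big(\int|\widehat\sigma(\theta_uu)|\dd\alpha\Big)^{2q}\ll D(\eta X)^d\,\Theta_M(r)\sup_y|\sigma|(B(y,r)).
\end{equation}
If the supremum is $O(D\Theta_M(r))$, the integral is $O(Dm(\eta)^a)$. In particular,
\begin{equation}\label{eq:single}
 \int|\widehat\beta(\theta_uu)|^q\dd\alpha\ll Dm(\eta)^a .
\end{equation}
\end{lem}

\begin{proof}
We may assume that the $\theta_u$ have the same sign. The integral equals $\int\widehat{\alpha'}\dd\sigma$, where $\alpha'$ is the image of $\alpha$ under $u\mapsto\theta_uu$, with unimodular weights. By H\"older's inequality, its $q$-th power is at most $\int\widehat{\alpha'^{*q}}\dd\sigma'$ for some $\sigma'$ with $|\sigma'|=|\sigma|$. The measure $|\alpha'^{*q}|$ is supported in $B(0,O(\eta M))$ and gives mass at most $D\Theta_M(r)$ to balls of radius $M^{-1}$. The double large sieve gives \eqref{eq:dls}.

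The quantity $(\eta X)^d\Theta_M(r)^2$ equals $\eta^{n-6}$ for $\eta\ge M^{-1}$, and $(\eta X)^{6-n}$ for $\eta\le M^{-1}$. So it is $\asymp m(\eta)^{n-6}$, which gives the second assertion. For \eqref{eq:single}, take $\sigma=\beta^{*q}$.
\end{proof}

\begin{lem}[Multiplicative inequality]\label{lem:mult}
Suppose that $\beta$ is $K$-structured. If $|\theta_u|,|\theta'_u|\le\frac12$ and $\eta\le|\theta_u-\theta'_u|\le2\eta$, then
\[
 \int|\widehat\beta(\theta_uu)\widehat\beta(\theta'_uu)|^q\dd\alpha\ll KD^2m(\eta)^a .
\]
\end{lem}

\begin{proof}
Let $F$ be the convolution of $\beta^{*q}$ with a smooth probability density at a scale which is a small multiple of $M^{-1}$. Then $|\widehat F|\ge\frac12|\widehat\beta|^q$ at the frequencies in question. Since $\Theta_M(M^{-1})=M^{-d}$, we have $0\le F\ll D$. The function $F_x(y)=F(y)F(y+x)$ vanishes identically unless $x$ lies in a set of volume at most $K$. Moreover
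\[
 \widehat F(\xi)\overline{\widehat F(\xi')}=\int\ee(-\ip{\xi'}x)\,\widehat{F_x}(\xi-\xi')\dd x .
\]
As $F_x\ll DF$, Lemma~\ref{lem:dls} applies to a constant multiple of $D^{-1}F_x$, with $\theta_u-\theta'_u$ in place of $\theta_u$. Integrating over $x$ gives the result.
\end{proof}

For $0<V\le1$ let $E_u(\beta,V)=\{\theta\in[-\frac12,\frac12]:|\widehat\beta(\theta u)|\ge V\}$.

\begin{lem}\label{lem:level}
If $\beta$ is $K$-structured, then
\[
 \Big(\int|E_u(\beta,V)|^2\dd\alpha\Big)^{1/2}\ll X^{-1}(KD^2V^{-2q})^{2/a}.
\]
\end{lem}

\begin{proof}
Let $R\ge1$. Suppose that no two points of $E_u$ are at a distance in $[R/X,1/R]$. Then each interval of length $1/R$ meets $E_u$ in a set of diameter at most $R/X$, so $|E_u|\le2R^2/X$. For the remaining $u$, choose two such points and apply Lemma~\ref{lem:mult} in each dyadic range of distances. This gives
\[
 \alpha\{u:|E_u|>2R^2/X\}\ll KD^2V^{-2q}R^{-a}.
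\]
Since $a\ge5$, summing over dyadic $R$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:split}
For $L\ge2$ there is a partition of the support of $\beta$, giving $\beta=\beta_0+\beta_1+\dots+\beta_J$, with the following properties.
\begin{enumerate}[(1)]
\item For $j\ge1$, $\beta_j$ has mass $\gg(LD)^{-C}$ and is $O((LD)^C)$-structured.
\item For $M^{-1}\le|\theta|\le\frac12$, we have $\big(\int|\widehat\beta_0(\theta u)|\dd\alpha\big)^{8q^2}\ll D|\theta|^{-4}L^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta'$ be the part of $\beta$ not yet removed. Let $\bar\beta$ be its image in $\ZZ^d$ under $y\mapsto\lfloor My\rfloor$, and put $f=\bar\beta^{*q}$. Then $\norm f_1\le1$ and $f\ll DM^{-d}$.

Suppose that $\norm{f*f}_2^2\le M^{-d}/L$. Then $f^{*4}\le M^{-d}/L$, so $\beta'^{*4q}(B(y,r))\ll r^d/L$ for $r\ge M^{-1}$. Applying \eqref{eq:dls} with $\sigma=\beta'^{*4q}$ and $\eta=|\theta|$, and then H\"older's inequality, gives (2) for $\beta_0=\beta'$.

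Otherwise let $P=\{f\ge M^{-d}/8L\}$, so that $\#P\le8LM^d$. In the sum
\[
 \norm{f*f}_2^2=\sum_{x_1+x_2=x_3+x_4}f(x_1)f(x_2)f(x_3)f(x_4),
\]
the terms with some $x_i\notin P$ contribute at most $M^{-d}/2L$. So $P$ contains $\gg L^{-1}D^{-4}M^{3d}$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem, there is $P'\subset P$ with $\#P'\gg(LD)^{-C}M^d$ and $\#(P'-P')\ll(LD)^C\#P'$. The Pl\"unnecke--Ruzsa inequality then gives $\#(qP'-qP')\ll(LD)^CM^d$. (For both, see \cite[Chapters 2 and 6]{TV}.) Since $f(P')\gg(LD)^{-C}$, some translate of $P'$ has $\bar\beta$-mass $\gg(LD)^{-C}$. The corresponding part of $\beta'$ satisfies (1). We remove it and repeat.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Suppose first that $\beta$ is $O(1)$-structured. The range $|\theta|\le X^{-1}$ is trivial. For dyadic $\eta\ge X^{-1}$, \eqref{eq:single} shows that $E_u(\beta,V)$ meets $\{\eta\le|\theta|\le2\eta\}$ only for $u$ in a set of measure
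\[
 \ll\min(1,DV^{-q}m(\eta)^a)\le(DV^{-q})^{10/a}m(\eta)^{10}.
\]
By Cauchy--Schwarz and Lemma~\ref{lem:level},
\[
 \int_{\eta\le|\theta|\le\min(2\eta,1/2)}|S|\dd\theta\ll X^{-1}D^{9/a}m(\eta)^5\int_0^1V^{-9q/a}\dd V .
\]
The last integral converges for large $n$, and $\sum_\eta m(\eta)\ll1$. This proves the second assertion.

In general, let $\Omega_V=\{\theta\in[-\frac12,\frac12]:|S(\theta)|\ge V\}$. By \eqref{eq:single},
\begin{equation}\label{eq:m}
 m(\theta)^{-1}\ll(D/V)^{q/a}\qquad(\theta\in\Omega_V).
\end{equation}
We claim that
\begin{equation}\label{eq:Omega}
 |\Omega_V|\ll X^{-1}V^{-1}(D/V)^{C/n}.
\end{equation}
For the part of $\Omega_V$ with $|\theta|\le M^{-1}$, this follows from \eqref{eq:m}. On the rest, \eqref{eq:m} gives $|\theta|\gg V/D$. Apply Lemma~\ref{lem:split} with $L$ a large multiple of $(D/V)^C$, so that $\int|\widehat\beta_0(\theta u)|\dd\alpha\le V/2$ for these $\theta$. Let $b_j$ be the mass of $\beta_j$, and let $E_{u,j}=E_u(\beta_j,b_jV/4)$. Then $|\widehat\beta_j(\theta u)|\le b_j(V/4+\mathbf 1_{E_{u,j}}(\theta))$ and $\sum b_j\le1$. So for these $\theta$,
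\[
 \frac V4\le\sum_{j\ge1}b_j\int\mathbf 1_{E_{u,j}}(\theta)\dd\alpha(u).
\]
Integrating over $\theta$ and applying Lemma~\ref{lem:level} to each $\beta_j$ proves \eqref{eq:Omega}. The polynomial losses in Lemma~\ref{lem:split} enter only to the power $2/a$. Finally, \eqref{eq:m} and \eqref{eq:Omega} give
\[
 \int|S|^2m^{-8}\dd\theta\ll X^{-1}\sum_{V\le1\text{ dyadic}}V(D/V)^{C/n}\ll X^{-1}D^{C/n}.\qedhere
\]
\end{proof}

\section{Counting}\label{sec:proof}

Let $X=M^2$ be large. Fix a smooth $\omega\ge0$ supported in $[\frac12,4]$ and equal to $1$ on $[\frac34,3]$. Put $Q_w=|\ip zw|$ and
\[
 S_X(\theta)=X^{-\delta}\sum_{w\in\scrW}\omega(Q_w/X)\,\ee(\theta Q_w).
\]

\begin{prop}\label{prop:SX}
The bound
\[
 \norm{S_Xm^{-4}}_{L^s[-1/4,1/4]}\ll X^{-1/s+\varepsilon}
\]
holds for $s=2$. If $\scrW$ lies in a lattice, it also holds for $s=1$.
\end{prop}

\begin{proof}
\emph{Step 1: cutting at the midpoint.} Let $Q=\ip zw=tX$ with $\frac12\le t\le4$. Let $J(t)$ be the volume of the set of $p\in\HH$ with $\ip zp,\ip wp\in[2M,3M]$. Put $z_0=\ip zz$ and $w_0=\ip ww$. Decomposing $p$ along the span of $z,w$ and its orthogonal complement gives
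\[
 J(t)=\frac{c_nX}{\sqrt{Q^2-z_0w_0}}\int_2^3\!\!\int_2^3\Big(\frac{2QXxy-X(w_0x^2+z_0y^2)}{Q^2-z_0w_0}-1\Big)^{n/2-1}dx\dd y .
\]
The bracket equals $2xy/t-1+O(X^{-1})\asymp1$. It is $\sinh^2$ of the distance from $p$ to the geodesic in the span of $z,w$, and it follows that these $p$ lie in $\scrC$. Moreover $\omega/J$ is smooth, uniformly in $X$.

For $p\in\scrC$, let $A_p$ and $B_p$ be the sets of vectors in $\Gamma z$ and $\scrW$, respectively, whose inner product with $p$ lies in $[2M,3M]$. Write $\omega=(\omega/J)J$, unfold the integral defining $J$, and apply Fourier inversion to $\omega/J$. We obtain
\begin{equation}\label{eq:unfold}
 |S_X(\theta)|\ll X^{-\delta}\int_\RR\int_{\Gamma\backslash\scrC}\Big|\sum_{u\in A_p}\sum_{w\in B_p}\ee\big((\theta+\lambda/X)\ip uw\big)\Big|\frac{dp\dd\lambda}{(1+|\lambda|)^{20}} .
\end{equation}

\emph{Step 2: regularity.} Represent $p$ by a point with $\dist(o,p)=h=h(p)$. Each $u\in A_p\cup B_p$ has an associated $\gamma\in\Gamma$ with $|\gamma^{-1}u|\ll1$ and $\ip{\gamma o}p\asymp M$, and each $\gamma$ occurs $O(1)$ times. For points of $\HH$ this is clear. For $u=\gamma z$ with $z$ null, it holds because $\ip z{p'}\asymp\ip o{p'}$ on $\scrC$. For spheres, apply Lemma~\ref{lem:foot} to the perpendicular from the point of the hull nearest to $p$.

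By (G1), the counting measures of $A_p$ and $B_p$, divided by a fixed multiple of $\phi_0(p)M^\delta$, have mass at most $1$. Move $p$ to $o$ by an isometry, and call the resulting measures $\alpha_p,\beta_p$. They are supported in $B(0,O(M))$. By (G4), the region $h>\frac12\log M$ contributes $O(M^{-n/4})$ to \eqref{eq:unfold}. This is negligible, because $m^{-4}\ll X^2$.

Let $h\le\frac12\log M$. Then $\ip uo\asymp\norm\gamma$. (For spheres, the feet of the perpendiculars from $o$ and from $p$ are within bounded distance of each other.) So each of $A_p,B_p$ is a union of $O(1+h)$ $M'$-families with $e^{-h}M\ll M'\ll e^hM$. The isometry distorts Euclidean distances by at most $e^h$. We apply Proposition~\ref{prop:mean} at a radius $\asymp e^hr$, together with the triangle inequality in $L^q$ and the bound $\phi_0\gg e^{-\delta h}$. This shows that $\alpha_p,\beta_p$ are $D$-regular with
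\[
 D\ll M^\varepsilon e^{Cnh}.
\]
If $\scrW$ lies in a lattice, then $qB_p-qB_p$ consists of lattice points in an ellipsoid which has volume $O(M^d)$ and contains the unit ball. There are $O(M^d)$ such points, so $\beta_p$ is $O(1)$-structured.

\emph{Step 3.} The range $|\lambda|>X/4$ in \eqref{eq:unfold} is negligible, and $m(\theta+\lambda/X)\ll(1+|\lambda|)m(\theta)$. By Minkowski's inequality and Proposition~\ref{prop:core},
\[
 \norm{S_Xm^{-4}}_s\ll X^{-1/s+\varepsilon}\int_{\Gamma\backslash\scrC}\phi_0(p)^2e^{Ch(p)}\dd p .
\]
The integral converges by (G4) when $n\ge2C$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:packing} and~\ref{thm:orbit}]
Let $X\le T\le2X$ and $H=X^{4/5}$. Let $\rho$ be an even real Schwartz function whose Fourier transform equals $1$ on $[-\frac18,\frac18]$ and is supported in $[-\frac14,\frac14]$. Put $\psi_1=\mathbf 1_{[0,\infty)}-\mathbf 1_{[0,\infty)}*\rho$ and $\psi_H(x)=\psi_1(x/H)$. The function
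\[
 \kappa(x)=\mathbf 1_{x\le T}-\omega(x/X)\psi_H(T-x)
\]
is smooth, equals $1$ for $x\le X/2$, vanishes for $x\ge4X$, and satisfies $\kappa^{(j)}\ll_jH^{-j}$. So its Mellin transform satisfies $\tilde\kappa(s)\ll_jX^{\Ree s}(X^{1/5}/|s|)^j$. The Fourier transform of $\psi_H$ vanishes for $|\theta|\le1/(8H)$, so $\tilde\kappa(s)=T^s/s+O(1)$ for bounded $s$ with $\Ree s\ge1$.

We write $\sum_w\kappa(Q_w)$ as the integral of $Z\tilde\kappa$ over $\Ree s=n+1$, and move the contour to a pole-free line with $\frac n2+1\le\Ree s\le\frac n2+2$. By Lemma~\ref{lem:zeta}, the new integral is $O(X^{n/2+2+(n+2)/5})$. Therefore
\[
 \sum_w\kappa(Q_w)=\sum_{s\in\scrE}c_sT^s+O(X^{\delta-1+\varepsilon}).
\]
It remains to bound $\sum_w\omega(Q_w/X)\psi_H(T-Q_w)$.

Write $\psi_H=(\psi_H-\psi_1)+\psi_1$. The Fourier transform of $\psi_H-\psi_1$ is supported in $1/(8H)\le|\theta|\le\frac14$, where it is $O(|\theta|^{-1})=O(m(\theta)^{-4})$. The rapidly decreasing function $|\psi_1|$ has a majorant whose Fourier transform is bounded and supported in $[-\frac14,\frac14]$. (Take a multiple of the sum of two translates of a Fej\'er kernel.) Since $\omega\ge0$, we obtain
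\[
 |E(T)|\ll X^{\delta-1+\varepsilon}+X^\delta\sum_{i=1}^2\Big|\int_{-1/4}^{1/4}b_i(\theta)S_X(\theta)\,\ee(-\theta T)\dd\theta\Big|,
\]
where $b_1,b_2\ll m^{-4}$ do not depend on $T$. Plancherel's theorem and the case $s=2$ of Proposition~\ref{prop:SX} give \eqref{eq:ms}. The case $s=1$ gives \eqref{eq:pw}.
\end{proof}

\appendix
\section{Continuation of the Dirichlet series}

\begin{lem}\label{lem:zeta}
The function $Z(s)$ continues meromorphically to $\Ree s>n/2$, with finitely many poles, all of them real. The poles greater than $\delta-1$ are simple and lie in $\scrE$, and the residue at $\delta$ is positive. Moreover $Z(s)\ll|s|^n$ for $\frac n2+1\le\Ree s\le n+1$ and $|\Imm s|\ge1$.
\end{lem}

\begin{proof}
By the spectral theorem, $R(s)=(\scrL-s(n-s))^{-1}$ is meromorphic on $\Ree s>n/2$, with simple poles at the eigenvalues. For $\Ree s\ge\frac n2+1$ bounded and $|\Imm s|\ge1$, it has norm $O(|s|^{-1})$ on $L^2$, and norm $O(1)$ from $L^2$ to $H^1$.

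For orbits, let $F_s(p)=\sum_\gamma\ip{\gamma z}p^{-s}$, so that $Z(s)=F_s(w)$. For $\Ree s>n$ this function is bounded and integrable on $\Gamma\backslash\HH$, and
\[
 (\scrL-s(n-s))F_s=s(s+1)F_{s+2}.
\]
Iterating $F_s=s(s+1)R(s)F_{s+2}$ continues $F_s$ in $L^2$, with $\norm{F_s}_2\ll|s|^{n/4+1}$ in the stated range. The same identity gives $\norm{\scrL^jF_s}_2\ll|s|^{n/4+1+2j}$. Now apply Sobolev's inequality at $w$.

For packings we follow \cite[Sections 2--4]{Ed}. Let $\scrS$ be the quotient by $\Gamma$ of the union of the planes $\Pi_\Sigma$. It has finite volume, because the unit neighbourhood of the convex core does. The unit collars on the outer sides of the planes are disjoint. So the one-dimensional Sobolev inequality shows that $\ell(f)=\int_\scrS f$ is bounded on $H^1(\Gamma\backslash\HH)$. Integrating $\htop^s$ over each plane gives, for $\Ree s>n$,
\begin{equation}\label{eq:period}
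 Z(s)=\frac{\Gamma(\frac{s+1}2)}{\pi^{n/2}\,\Gamma(\frac{s-n+1}2)}\int_\scrS\sum_{\gamma\in\Gamma}\htop(\gamma p)^s\dd p .
\end{equation}
Let $\chi$ be a smooth function of the Euclidean norm on the upper half-space which equals $1$ near $\infty$. Choose it so that its support misses the planes and embeds in $\Gamma\backslash\HH$. Then $\eta_s=(\scrL-s(n-s))(\chi\htop^s)$ has bounded support and is $O(|s|\htop^{\Ree s+2})$. So it is holomorphic in $L^2$ for $\Ree s>n/2$, with norm $O(|s|)$. For $\Ree s>n$, the sum over $\Gamma$ of $(1-\chi)\htop^s$ is bounded and integrable, and therefore equals $-R(s)\eta_s$. Hence the integral in \eqref{eq:period} is $-\ell(R(s)\eta_s)$. This gives the continuation, and $Z(s)\ll|s|^{n/2+1}$.

In both cases the series diverges for $s<\delta$; for packings this follows from \eqref{eq:period}. By Landau's theorem $\delta$ is a pole, and its residue is positive.
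\end{proof}

\section{The critical exponent of a packing}

The next lemma is a version of a theorem of Larman \cite{La} on disk packings of a square. We include a proof for our setting.

\begin{lem}\label{lem:larman}
There is an absolute constant $\tau>0$ such that every Kleinian sphere packing in $\RR^n$, $n\ge2$, has $\delta\ge n-1+\tau$.
\end{lem}

\begin{proof}
Let $\frac12\le\sigma<1$, and suppose that $\delta<n-\sigma$. We show that $1-\sigma$ is bounded below. By Lemma~\ref{lem:foot} and (G1), we have $\sum\mathsf r(\Sigma)^{n-\sigma}<\infty$. Transfer the packing to $S^n$. A random great $2$-sphere meets a ball of radius $r$ with probability $O(r^{n-2})$. Hence some such sphere is covered, up to a null set, by at least two disjoint open disks $D_i$ whose radii satisfy $\sum r_i^{2-\sigma}<\infty$.

After a M\"obius map, $D_0$ is a hemisphere and the centre of the opposite hemisphere lies in no disk. Then $r_i\le\pi/4$ for $i\ge1$. Order the disks by decreasing radius, and put $I(A,B)=\int_A\int_B|x-y|^{-2-\sigma}$. With absolute implied constants,
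\[
 I(D_i,S^2-D_i)\gg\frac{r_i^{2-\sigma}}{1-\sigma},\qquad\sum_{j<i}I(D_i,D_j)\ll r_i^{2-\sigma}.
\]
The second bound is clear for the disks at distance at least $r_i$ from $D_i$. There are boundedly many other $D_j$ with $j<i$, and each lies in a hemisphere disjoint from $D_i$. The integral over $D_i$ of the distance to a tangent great circle, raised to the power $-\sigma$, is $O(r_i^{2-\sigma})$ uniformly for $\sigma\le1$. This proves the second bound. Since
\[
 \sum_iI(D_i,S^2-D_i)=2\sum_i\sum_{j<i}I(D_i,D_j),
\]
we obtain $1-\sigma\gg1$.
\end{proof}

\end{document}
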